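\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KJo}{KJ^{\mathrm{odd}}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\uu}{\mathbf{u}}
\DeclareMathOperator{\Tors}{Tors}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Khovanov-Jacobsson invariants of all closed surfaces]
{Khovanov-Jacobsson invariants of all closed surfaces in Bar-Natan's theory and in the odd theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Khovanov cohomology, closed surface, mixed invariant, double branched cover, theta divisor.}

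\begin{abstract}
Tanaka showed that the invariant of a surface-knot derived from Bar-Natan's theory depends only on the genus. We treat all smooth closed surfaces in $\R^4$, connected or not and orientable or not. In Bar-Natan's theory we prove that the secondary (mixed) invariant also vanishes, which answers a question of Lipshitz and Sarkar. In the odd theory we define a polynomial on the homology of the double branched cover and compute it for every surface. It is non-zero exactly when the cover is positive definite, and it then splits into the coordinates of an orthonormal basis. The existence of this basis is part of the conclusion, so we obtain Donaldson's diagonalization theorem for these covers without gauge theory.
\end{abstract}

\maketitle

\section{Introduction}

Khovanov's cohomology theory \cite{Kh} assigns to a link cobordism a homomorphism, well defined up to sign \cite{Jac,BN}. Applied to a closed surface $F\subset\R^4$ it gives an integer, the Khovanov-Jacobsson number. Bar-Natan's deformation refines this to an element $BN(F)\in\Z[t]$, whose sign we ignore. Tanaka \cite{Ta} proved that if $F$ is connected and oriented, of genus $g$, then
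\begin{equation}\label{eq-tanaka}
BN(F)=0\ \text{ for even } g,\qquad BN(F)=2^gt^{(g-1)/2}\ \text{ for odd } g.
\end{equation}
Rasmussen \cite{Ras} independently showed that every torus has Khovanov-Jacobsson number $2$.

Later work has gone in two directions. The first keeps the theory and allows more surfaces. Gujral and Levine \cite{GuL} showed that the Khovanov-Jacobsson number does not detect the linking of components. Lipshitz and Sarkar \cite{LS} observed that $BN(F)=0$ for non-orientable $F$. They used this to define a secondary invariant $\Phi_F$, the \emph{mixed invariant}, when the crosscap number of $F$ is at least three. They proved that $\Phi_F=0$ for closed connected $F$, and asked whether $\Phi_F$ can distinguish disconnected surfaces \cite[Question 1]{LS}.

The second direction uses the odd theory of Ozsv\'ath, Rasmussen and Szab\'o \cite{ORS}. Migdail and Wehrli \cite{MW1} proved its functoriality and derived a number $n(F)$ from a punctured $2$-knot $F$. They conjectured that $n(F)=|H_1(\Sigma)|$, where $\Sigma$ is the double cover of $S^4$ branched along $F$, and proved this for ribbon $2$-knots \cite{MW2}. Spyropoulos, Vidyarthi and Zhang \cite{SVZ} proved it for all $2$-knots by using Daemi's abelian gauge theory \cite{Da}, and showed that tori give zero.

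In this paper we settle both computations for every closed surface. Surfaces are smooth and non-empty, and no other hypothesis is made.

\begin{theorem}\label{th-even}
Let $F\subset\R^4$ be a closed surface.
\begin{itemize}
\item[(i)] If the components of $F$ are all orientable and have odd genera $g_1,\dots,g_r$, then $BN(F)=\prod_i2^{g_i}t^{(g_i-1)/2}$. Otherwise $BN(F)=0$.
\item[(ii)] If $F$ has crosscap number at least three, then $\Phi_F=0$, in both of the deformations considered in \cite{LS}.
\end{itemize}
\end{theorem}

Part (i) is essentially known from \cite{Ta,GuL,LS}. Part (ii) is new, and it answers the question of Lipshitz and Sarkar in the negative.

In the odd theory we define integers
\[
\KJo_F(\gamma_1,\dots,\gamma_j;v),\qquad \gamma_i\in H_1(\Sigma),\quad v\in H_2(\Sigma),
\]
up to one overall sign. The classes $\gamma_i$ are inserted as dots, and $v$ is inserted by reverse saddles. Let $\Gamma_F$ be the intersection lattice $H_2(\Sigma)/\Tors$, with the orientation convention of Section~\ref{sec-odd}. The zero lattice counts as positive definite.

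\begin{theorem}\label{th-odd}
Let $F\subset\R^4$ be a closed surface.
\begin{itemize}
\item[(i)] If $\Gamma_F$ is not positive definite, or if $j\neq b_1(\Sigma)$, then $\KJo_F=0$.
\item[(ii)] If $\Gamma_F$ is positive definite, then it has an orthonormal basis $\ee_1,\dots,\ee_n$, and for $j=b_1(\Sigma)$ we have
\[
\KJo_F(\gamma_1,\dots,\gamma_j;v)=\pm\,|\Tors H_1(\Sigma)|\,\det(\gamma_1,\dots,\gamma_j)\prod_{i=1}^n(\ee_i\cdot v).
\]
The determinant is taken in the lattice $H_1(\Sigma)/\Tors$.
\end{itemize}
\end{theorem}

The simplest case extends the result of \cite{SVZ} to any number of components of any genera.

\begin{cor}\label{cor-link}
For every orientable closed surface $F$, the number $n(F)$ is $|H_1(\Sigma)|$ if $\Sigma$ is a rational homology sphere, and is $0$ otherwise.
\end{cor}

The basis in Theorem~\ref{th-odd} is produced by the proof. We therefore get a proof without gauge theory of the following case of Donaldson's theorem \cite{Do}.

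\begin{cor}\label{cor-don}
If the double cover of $S^4$ branched along a smooth closed surface has a definite intersection form, then this form is diagonalizable over $\Z$.
\end{cor}

This is false for locally flat surfaces \cite{CG}. It implies that a definite Goeritz lattice of rank $n$ of a smoothly slice knot embeds, up to sign, in $\Z^n$: apply it to the union of the checkerboard surface and the slice disk. This is the obstruction used by Lisca \cite{Li} for $2$-bridge knots. Our method does not give Donaldson's theorem for arbitrary four-manifolds.

For Theorem~\ref{th-even} we use the differential of Batson and Seed \cite{BS}, which was first applied to surfaces in \cite{GuL}. For Theorem~\ref{th-odd} we construct a spectral sequence from the odd theory to the cohomology of a line bundle on a power of an elliptic curve. It plays the part that Lee's theory plays in \cite{Ras} and Daemi's plays in \cite{SVZ}. The surface gives a theta function, and the cube filtration forces this function to vanish to the largest possible order. The same line bundles, due to Looijenga, are attached to linking forms in \cite{GKMP}. Reverse saddles were used modulo $2$ by Nahm \cite{Na} to obtain non-zero maps from non-orientable surfaces.

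Section~\ref{sec-Kh} reviews the two theories. Sections~\ref{sec-KJ} and~\ref{sec-odd} describe the invariants of closed surfaces. Sections~\ref{sec-pf1} and~\ref{sec-pf2} contain the proofs.

\section{Khovanov's cohomology theories}\label{sec-Kh}

\subsection{Bar-Natan's theory}\label{subsec-BN}
Let $V'=\Z[t][x]/(x^2-t)$, with $\Delta(1)=1\otimes x+x\otimes1$, $\epsilon(1)=0$ and $\epsilon(x)=1$. The elements $1$ and $x$ have degrees $1$ and $-1$, and $t$ lowers degree by $4$. Let $C(D)$ be the complex of a diagram $D$ over $V'$. We use two gradings on it: the \emph{height}, which is the number of $1$-smoothings, and the \emph{degree} in the tensor powers of $V'$, with no shifts. Every saddle has degree $-1$.

The differential is a sum $d=\sum d_e$ over the crossings. A point $p$ of $D$ gives an operator $x_p$, called a \emph{dot}, which commutes with all saddles. Let $h_e$ be the reverse saddle at $e$, with the same signs as $d_e$. Then $h_e^2=0$, the map $h_e$ anticommutes with $d_f$ and $h_f$ for $f\ne e$, and
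\begin{equation}\label{eq-slide}
d_eh_e+h_ed_e=x_p+x_{p'}.
\end{equation}
Here $p,p'$ lie just before and just after $e$ on either one of its two strands (cf.\ \cite{HN}).

Suppose that $D$ represents a trivial link with $c$ components and has $n_-(D)$ negative crossings. Then $C(D)$ is homotopy equivalent to a degree shift of $V'^{\otimes c}$, placed at height $n_-(D)$. A dot on the $i$th component acts as $\pm x$ on the $i$th factor. The top degree parts of this module and of its $\Z[t]$-dual are infinite cyclic. We call their generators, $1^{\otimes c}$ and $\epsilon^{\otimes c}$, the \emph{top classes}.

\subsection{The odd theory}\label{subsec-ORS}
The reduced odd complex \cite{ORS} assigns to a resolution the exterior algebra on the differences of its circles. A merge acts by the natural projection, and a split by left multiplication with the difference of the two new circles. The edges of the cube are given signs that make all faces anticommute.

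One further condition is imposed on the \emph{ladybug} faces, where two interleaved arcs are attached to one circle and both composites vanish. If the two merges of such a face are normalized to have sign $+$, then the two signed splits match the two new circles of one with those of the other. There are two matchings, a left and a right one, determined by the orientation of the plane. The same one must occur on all ladybug faces. The two options are called types X and Y, and they give the same link invariant \cite{ORS,MW1}. For a trivial link with $c$ components it is $\bigwedge\Z^{c-1}$ in cohomological degree zero, where the generators of $\Z^{c-1}$ lower the quantum degree by two.

\section{Khovanov-Jacobsson numbers and mixed invariants}\label{sec-KJ}

\subsection{Banded diagrams}
A \emph{banded diagram} $(D,Y)$ consists of a diagram $D$ of a trivial link and a set $Y$ of disjoint short planar bands, such that surgery along all the bands gives a diagram $D'$ of a trivial link. Capping off both ends with standard disks gives a closed surface, and every closed surface $F$ arises in this way \cite{KSS,Kam}. The two diagrams have the same set $X$ of crossings. Put
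\[
k=n_-(D)-n_-(D').
\]
Then $-2k$ is the normal Euler number of $F$ \cite[Section 3]{LS}.

Let $s:C(D)\to C(D')$ be the composite of the band saddles. Let $a$ be a cycle in $C(D)$ and $b$ a cocycle on $C(D')$ that represent the top classes, each supported at a single height. Reidemeister moves induce graded isomorphisms, so
\[
BN(F)=\pm b(sa).
\]

\subsection{The mixed invariant}
We recall the definition in \cite{LS}, first over $\Q[t]$. Suppose that the crosscap numbers of the components of $F$ add up to at least three. Cut $F$ along a link into two non-orientable halves. The cycle given by the lower half becomes a boundary $dz$ when $t$ is inverted. Applying the upper half to $z$ gives $\Phi_F\in\Q[t^{\pm1}]/\Q[t]$. Up to sign, this depends only on $F$.

The invariants of \cite{LS} are defined in this way for $V'\otimes\Z[1/2]$ and for $\Z[H][x]/(x^2-Hx)$, and over other ground rings by change of coefficients. Tensoring with $\Q$ kills no non-zero value of either. Over $\Q$, the substitution $x\mapsto x-H/2$ identifies the second Frobenius algebra with $V'$ at $t=H^2/4$. It is therefore enough to prove Theorem~\ref{th-even}(ii) over $\Q[t]$.

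We need a formula for $\Phi_F$. Extend scalars to $\Q[t^{\pm1/2}]$, and cut the diagram into segments at the crossings and bands. As in \cite{BM}, the complexes split into simultaneous eigenspaces $C_\kappa$ of the dots, where $\kappa$ labels each segment with $\pm\sqrt t$. All saddles respect this splitting.

Call $\kappa$ \emph{bad at $e$} if \eqref{eq-slide} is non-zero on $C_\kappa$, and \emph{good} if it is bad at no crossing. For each bad $\kappa$ choose such a crossing $e$, and put $G=h_e/(x_p+x_{p'})$ on $C_\kappa$. Put $G=0$ on the good summands. Then $dG+Gd$ is the projection to the bad part, so the bad part is acyclic.

Fix a checkerboard colouring, and orient each segment as the boundary of its black or its white side, according to its label. If $\kappa$ is good, these orientations agree across the crossings. If also $s(C_\kappa)\ne0$, then the four labels at each band are equal, and we obtain an orientation of $F$.

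Hence, when $F$ is non-orientable, the image of $s$ lies in the bad part. In that case $BN(F)=0$, and we define
\[
\Phi(D,Y)=b(z)\in\Q[t^{\pm1/2}]/\Q[t^{1/2}],\qquad\text{where $z$ is bad and } dz=sa.
\]
For example, one may take $z=Gsa$. The value does not depend on $z$, because the bad part is acyclic. Replacing $a$ by $a+dc$ or $b$ by $b+\varphi d$ changes it by $b(sc)$ or $\varphi(sa)$, which lie in $\Z[t]$. So it depends only on the top classes. It vanishes unless $k=1$, by comparison of heights.

\begin{lem}\label{lem-mixed}
A closed surface $F$ with crosscap number at least three has a banded diagram such that $\Phi_F=\pm\Phi(D,Y)$.
\end{lem}

\begin{proof}
We arrange that $Y=Y_0\sqcup Y_1$, where both halves of $F$ are non-orientable when the bands of $Y_0$ are attached first. If $F$ has two non-orientable components, let $Y_0$ consist of the bands of one of them. Otherwise, one component has crosscap number at least three. Handle slides on it are realized by band slides, which are isotopies of $F$. By the classification of surfaces through handle slides, we may assume that two of its bands are twisted bands with adjacent feet. Put one in $Y_0$ and the other in $Y_1$.

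Write $s=s_1s_0$ accordingly. The argument above shows that $s_0a$ is bad, so $s_0a=d(Gs_0a)$. Therefore $\Phi_F=\pm b(s_1Gs_0a)=\pm b(Gsa)$.
\end{proof}

\section{The invariant derived from the odd theory}\label{sec-odd}

\subsection{The Goeritz lattice}
In this section and in Section~\ref{sec-pf2}, we assume that $D$ and $D'$ are connected and that all bands lie in white regions. This can always be arranged. Pushing a finger of the diagram under a band reverses the colour around that band, and further fingers, away from the bands, connect the diagrams.

Let $\mathcal G$ be the plane graph whose vertices are the black regions of $D$ and whose edges are $X\sqcup Y$, oriented arbitrarily. The edges in $Y$ form a forest, since the black regions of $D'$ are disks. Let $\Lambda$ be the group of integer functions on the vertices, modulo constants. For an edge $e$ define $\alpha_e\in\Lambda^*$ by
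\[
\alpha_e(v)=v_e=v(\text{head of }e)-v(\text{tail of }e).
\]
For $e\in X$ let $\varepsilon_e=1$ if the $0$-smoothing joins the black regions, and $\varepsilon_e=-1$ otherwise. The Goeritz form of $D$ is
\[
Q=\sum_{e\in X}\varepsilon_e\,\alpha_e\otimes\alpha_e .
\]
The Goeritz form $Q'$ of $D'$ is its restriction to $\Lambda'=\{v: v_y=0\text{ for all }y\in Y\}$. Let $N$ and $N'$ be the radicals of $Q$ and $Q'$, and let $\Lambda'^\perp\subset\Lambda$ be the orthogonal complement of $\Lambda'$.

Push the white surface of $D$ into the four-ball, and let $B$ be the double cover branched along it. Then $H_1(B)=0$ and $H_2(B)=\Lambda$, and the intersection form is $Q$ up to a universal sign \cite{GL,AK}. We fix the orientation of four-space that makes this sign positive.

\begin{lem}\label{lem-top}
The lattices $\Lambda/N$ and $\Lambda'/N'$ are unimodular. Moreover
\[
H_1(\Sigma)=\coker(Q:\Lambda\to\Lambda'^*),\qquad H_2(\Sigma)=\Lambda'^\perp/(N+N'),
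\]
and the intersection form of $\Sigma$ is induced by $Q$.
\end{lem}

\begin{proof}
Define $B'$ from $D'$ in the same way. The boundaries of $B$ and $B'$ are connected sums of copies of $S^1\times S^2$. Their first homology groups, $\coker Q$ and $\coker Q'$, are thus free, which gives the first claim. Their second homology groups are $N$ and $N'$.

The white surface of $D'$ is that of $D$ cut along the bands. Hence $B=B'\cup Z$, where $Z$ is the double cover branched along the saddle part of $F$, and $H_2(B')\to H_2(B)$ is the inclusion $\Lambda'\subset\Lambda$. By excision and duality, the sequence of the pair $(B,Z)$ reads
\[
0\to H_2(Z)\to\Lambda\xrightarrow{Q}\Lambda'^*\to H_1(Z)\to0 .
\]
Finally, $\Sigma$ is obtained from $Z$ by attaching $3$- and $4$-handles, and these kill exactly the image of $H_2(\partial Z)$.
\end{proof}

\subsection{The complex of the graph}
We write the odd complex in terms of $\mathcal G$; compare \cite{Bl,DL}. Regard $S\subset X\sqcup Y$ as a spanning subgraph. It corresponds to the resolution in which the black regions are joined exactly at the edges of $S$. Put
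\[
M_S=\bigwedge\bigl(\widetilde H_0(S)\oplus H_1(S)\bigr),
\]
with $\widetilde H_0(S)$ in degree $1$ and $H_1(S)$ in degree $-1$. From now on, in the odd theory, ``degree'' refers to this grading.

Let $\beta_e\in H^1(\mathcal G)$ be the class of the edge $e$. The relations among these classes are
\begin{equation}\label{eq-cut}
\sum_{e\in X\sqcup Y}v_e\beta_e=0\qquad(v\in\Lambda).
\end{equation}
The group $W=\Lambda^*\oplus H^1(\mathcal G)$ acts on $M_S$ in degree one: $\Lambda^*=\widetilde H_0(\text{vertices})$ acts by multiplication, and $H^1(\mathcal G)$ by contraction. Then $M_S$ is free of rank one over $\bigwedge W_S$, on a generator of degree $-b_1(S)$, where
\[
W_S=\widetilde H_0(S)\oplus H^1(S)=W/\langle\alpha_e\ (e\in S),\ \beta_e\ (e\notin S)\rangle .
\]

For $e\notin S$, inclusion induces a $W$-linear map $s_e:M_S\to M_{S\cup e}$. If $e$ joins two components of $S$, then $s_e$ is onto, with kernel $\alpha_eM_S$. Otherwise it is injective, with image $\beta_eM_{S\cup e}$. In both cases there is a unique map $s_e^*:M_{S\cup e}\to M_S$ such that
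\begin{equation}\label{eq-ss}
s_e^*s_e=\alpha_e,\qquad s_es_e^*=\beta_e .
\end{equation}
It has degree one and anticommutes with $W$. Extend $s_e$ and $s_e^*$ by zero to the other summands. For $e\neq f$ we have
\begin{equation}\label{eq-comm}
s_es_f=s_fs_e,\qquad s_es_f^*=s_f^*s_e,\qquad s_e^*s_f^*=-s_f^*s_e^* .
\end{equation}
The first relation is clear. The others follow from Lemma~\ref{lem-real} below, whose proof does not use them.

Take exterior variables $\theta_e$ of degree one for the crossings with $\varepsilon_e=-1$. Let $\iota_e=\partial/\partial\theta_e$, and let $\theta_S$ be the product of the variables with $e\in S$. Using the Koszul sign rule, set
\[
\mathsf C=\bigoplus_{S\subset X}\theta_SM_S,\qquad \mathsf C'=\bigoplus_{S\supset Y}\theta_SM_S,\qquad
(d_e,h_e)=\begin{cases}(s_e^*,\ s_e)&\text{if }\varepsilon_e=1,\\ (\theta_es_e,\ s_e^*\iota_e)&\text{if }\varepsilon_e=-1.\end{cases}
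\]
Let $d=\sum_{e\in X}d_e$ and $s=\prod_{y\in Y}s_y:\mathsf C\to\mathsf C'$. Give the summand $S$ the \emph{weight} $\sum_{e\in X\setminus S}\varepsilon_e$.

The differential $d$ raises degree and weight by one, and $s$ is a chain map that preserves both. The maps $h_e$ preserve degree and lower weight by one. They commute with each other and with $W$, and $h_e^2=0$. By \eqref{eq-ss} and \eqref{eq-comm},
\begin{equation}\label{eq-dh}
dh_e-h_ed=\varepsilon_e\alpha_e-\beta_e .
\end{equation}

\begin{lem}\label{lem-ORS}
The complexes $\mathsf C$ and $\mathsf C'$ are the reduced odd complexes of $D$ and $D'$, and $s$ is the map of the saddles. The cohomology $H(\mathsf C)$ is free of rank $2^{\rk N}$ and is concentrated in weight $\sign Q$. Its parts of lowest and of highest degree are infinite cyclic. The same holds for $\mathsf C'$, with $N'$ and $Q'$.
\end{lem}

\begin{proof}
Send each circle of the resolution $S$ to the pair consisting of its adjacent black and white regions. By the Mayer--Vietoris sequence and planar duality, this identifies the group of differences of circles with $W_S$. The class $\beta_e$ corresponds to the white region on the left of $e$ minus the one on the right.

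Convert the left action of $\bigwedge W_S$ into a right action by the sign rule. Then the $d_e$ are right linear, and they are the merge and split maps up to sign. They anticommute by \eqref{eq-comm}. This also applies to the bands, regarded as further crossings with $\varepsilon=-1$.

On a ladybug face, one arc lies in a black region and the other in a white one. So the face has crossings $e,f$ with $\varepsilon_e=1$ and $\varepsilon_f=-1$, and its initial state is $S\cup e$, where $e,f\notin S$. Both edges join the same two components of $S$. Let $g$ be a generator at $S$, and let $g'$ be the generator at $S\cup e\cup f$ with $s_e^*g'=s_fg$. Put
\[
g_{00}=s_eg,\qquad g_{10}=g,\qquad g_{01}=-\theta_fg',\qquad g_{11}=\theta_fs_fg .
\]
Then
\[
d_fg_{10}=d_eg_{01}=g_{11},\qquad d_eg_{00}=\alpha_eg_{10},\qquad d_fg_{00}=\beta_eg_{01}.
\]
The circle at the head of $e$ is thus matched with the circle on the left of $e$. A coloured ladybug configuration is unique up to orientation-preserving homeomorphisms of $S^2$, and this rule is preserved by them and by reversing $e$. Hence all ladybug faces have the same matching, as required.

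The weight is the cohomological grading up to a shift. Up to a constant, the quantum grading is twice the weight minus twice the degree. By Section~\ref{subsec-ORS}, the cohomology is as stated and lies in the weight $\sigma_0$ of the oriented resolution. The formula of Gordon and Litherland \cite{GL} says that $\sign Q-\sigma_0$ is, up to sign, the signature of the link. This is zero for a trivial link.
\end{proof}

\subsection{The invariant}
For $v\in\Lambda'^\perp$ put
\[
\mu(v)=\sum_{e\in X}v_eh_e,\qquad w(v)=\sum_{y\in Y}v_y\beta_y .
\]
The functional $Q(v,\cdot)$ is a combination of the $\alpha_y$ with $y\in Y$, so it acts as zero on $\mathsf C'$. By \eqref{eq-cut} and \eqref{eq-dh}, we have $d\mu(v)-\mu(v)d=w(v)$ on $\mathsf C'$. For a variable $u$, the automorphism $e^{u\mu(v)}=\prod_{e\in X}(1+uv_eh_e)$ therefore satisfies
\begin{equation}\label{eq-twist}
d\,e^{u\mu(v)}=e^{u\mu(v)}\bigl(d+uw(v)\bigr).
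\end{equation}
This is an isomorphism of the kind used for twisted Khovanov complexes in \cite{Jae,Man}. Since $w(v)s=0$, the composite $e^{\mu(v)}s$ is a chain map.

Let $a$ generate the lowest degree part of $H(\mathsf C)$, and let $b:H(\mathsf C')\to\Z$ be the projection to the highest degree part. These correspond to the births and the deaths. For $\gamma_i\in\Lambda^*$ and $v\in\Lambda'^\perp$ we define
\[
\KJo_F(\gamma_1,\dots,\gamma_j;v)=b\bigl(e^{\mu(v)}s(\gamma_1\cdots\gamma_j\,a)\bigr).
\]
This is multilinear in the $\gamma_i$. By comparison of weights, it is a homogeneous polynomial in $v$ of degree $k=\sign Q-\sign Q'$, and it is zero if $k<0$. We prove Theorem~\ref{th-odd} for every banded diagram of the above kind. It follows that $\KJo_F$ depends only on the classes of $\gamma_i$ and $v$ in $H_*(\Sigma)$ and, up to sign, not on the diagram.

If $F$ is orientable, then $k=0$, and for $j=0$ the invariant is $b(sa)$. The punctured surface is a cobordism from the empty link to the unknot, and $\pm b(sa)$ is the coefficient of $1$ in the class it defines. Its absolute value is the number $n(F)$ of \cite{MW1,SVZ}.

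\section{Proof of Theorem~\ref{th-even}}\label{sec-pf1}

We return to the complexes over $V'$. Write $F=F_1\cup F_2$, where each $F_i$ is a non-empty union of components, with banded diagram $(D_i,Y_i)$. Call a crossing \emph{mixed} if it involves both $D_1$ and $D_2$, and \emph{pure} otherwise. The \emph{split diagram} is the disjoint union of $(D_1,Y_1)$ and $(D_2,Y_2)$.

Give each passage of a strand through a crossing the sign $+1$ or $-1$, according as the region on its left on entering is black or white. This does not depend on the direction of travel. The signs alternate along a component, and the two passages through one crossing have opposite signs. For a mixed crossing $e$, let $\nu_e$ be the sign of the passage of $D_1$. Following \cite{BS}, put
\[
\xi=\sum_{e\text{ mixed}}\nu_eh_e,\qquad \partial=d+\xi .
\]
The signed sum of \eqref{eq-slide} over all passages of $D_1$ is zero, since the signs alternate. The two terms at a pure crossing cancel, so $d\xi+\xi d=0$. Thus $\partial$ is a differential of degree $-1$ on $C(D)$ and $C(D')$, and it commutes with $s$ and the dots. Since $G$ anticommutes with $\xi$, the map $\partial G+G\partial$ is again the projection to the bad part.

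\begin{lem}\label{lem-pert}
For a diagram of a trivial link, the cohomologies of $d$ and $\partial$ are isomorphic as graded modules over the dots. The top classes for $\partial$ are represented by $a$ plus terms of smaller height, and by $b$ plus functionals supported at greater heights.
\end{lem}

\begin{proof}
Filter by the sum of height and degree, which $d$ preserves and $\xi$ lowers by two. The first page is the cohomology of $d$. It lies at one height, while the $r$th differential changes height by $1-2r$. So the spectral sequence degenerates. The same holds for the dual complex.
\end{proof}

Next filter $\partial$ by the \emph{pure height}, the number of $1$-smoothings at pure crossings.

\begin{lem}\label{lem-E1}
The first pages for $D$ and $D'$, with their differentials and the map $s$, are isomorphic to the complexes and the saddle map of the split diagram, up to a shift of degree. Each dot $x_p$ corresponds to $\pm x_p$, with a sign that is constant near each pure crossing and each band.
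\end{lem}

\begin{proof}
Resolve all pure crossings and bands. What remains is a pair $O_1,O_2$ of systems of disjoint circles, with differential
\[
\partial_0=\sum_{e\text{ mixed}}(d_e+\nu_eh_e).
\]
Changing a mixed crossing exchanges $d_e$ and $h_e$ up to sign. As $\nu_e=\pm1$, this does not change the complex, up to an isomorphism commuting with the dots. So we may put $O_1$ above $O_2$, and the link becomes trivial. By Lemma~\ref{lem-pert}, the cohomology of $\partial_0$ is free of rank one over the tensor product of one copy of $V'$ for each circle.

By \eqref{eq-slide}, the action of $x_p$ on this cohomology changes sign when $p$ passes a mixed crossing. For $p$ on $O_1$, let $\bar x_p=\pm x_p$ according to the colour of $p$ in a checkerboard colouring of $D_2$ alone. Define $\bar x_p$ symmetrically on $O_2$. Then $\bar x_p$ depends only on the circle containing $p$.

Consider the two opposite saddles at a pure crossing or a band. They induce homogeneous maps that commute with all $\bar x_p$. Let $\mathcal A$ be the tensor product of copies of $V'$ on the side with fewer circles. The merge is the standard one times some $c\in\mathcal A$. The split is the standard one times some $c'\in\mathcal A$, because the annihilator of $x\otimes1-1\otimes x$ is generated by $\Delta(1)$. Their composite on $\mathcal A$ is $\pm2\bar x_p$, which is not a zero divisor. Hence $cc'=\pm1$, and $c,c'\in\{\pm1\}$ by homogeneity.

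Thus the cube on the first page is the cube of the split diagram, up to signs on the edges. Corresponding faces of the two cubes commute or anticommute alike, and no composite of two saddles is zero. The discrepancy in signs is therefore a cocycle on the cube, and it is removed by changing the signs of generators.
\end{proof}

\begin{lem}\label{lem-split}
We have $BN(F)=BN(F_1)BN(F_2)$. If $F_1$ is non-orientable, then $\Phi(D,Y)=\pm\Phi(D_1,Y_1)\,BN(F_2)$.
\end{lem}

\begin{proof}
Both formulas hold for the split diagram. For the second, take $z=z_1\otimes s_2a_2$, where $z_1$ is bad and $dz_1=s_1a_1$; here $a_i$ and $s_i$ belong to $(D_i,Y_i)$. We compare $(D,Y)$ with the split diagram. The two have the same $k$, since the normal Euler number is additive. So we may assume that $k=0$ for the first formula and $k=1$ for the second.

Let $\hat a$ and $\hat b$ represent the top classes for $\partial$. As in Section~\ref{sec-KJ}, the quantities
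\[
\hat b(s\hat a)\qquad\text{and}\qquad \hat b(Gs\hat a)\bmod\Q[t^{1/2}]
\]
do not depend on the representatives. With those of Lemma~\ref{lem-pert}, only the terms $a$ and $b$ meet at the same height. The quantities are therefore $\pm BN(F)$ for $k=0$ and $\pm\Phi(D,Y)$ for $k=1$.

By Lemma~\ref{lem-E1}, the second page for $D$ lies in a single pure height $i$, and that for $D'$ lies in pure height $i-k$. Both spectral sequences degenerate, as do their duals. We may therefore take $\hat a$ in pure heights $\ge i$, and $\hat b$ vanishing in pure heights $>i-k$, with leading terms that represent the top classes of the split diagram. For $k=0$ this proves the first formula.

Let $k=1$. In defining $G$, choose a mixed crossing whenever $\kappa$ is bad at one. On those summands $G$ preserves the pure height, so they contribute nothing to $\hat b(Gs\hat a)$. They are also acyclic for $\partial_0$. The remaining labellings correspond, through the $\bar x_p$, to the labellings of the split diagram, and bad ones correspond to bad ones. On these summands $G$ lowers the pure height by one and anticommutes with $\partial_0$. It induces a contraction of the bad part of the first page. Only the leading terms of $\hat a$ and $\hat b$ contribute, and they give $\Phi$ of the split diagram.
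\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-even}]
Part (i) follows from Lemma~\ref{lem-split}, formula \eqref{eq-tanaka}, and the vanishing of $BN$ for non-orientable surfaces.

For (ii), take the diagram constructed in Lemma~\ref{lem-mixed}. Let $F_1$ be a non-orientable component, and let $F_2$ be the rest. If $F_2$ is non-orientable, then $BN(F_2)=0$, and Lemma~\ref{lem-split} gives $\Phi_F=0$.

Otherwise $F_1$ has crosscap number at least three, and $\Phi(D_1,Y_1)=\pm\Phi_{F_1}$. This is zero by \cite[Corollary 6.22]{LS}. (Over $\Q[t]$ the reason is short: only $k=1$ matters, and then $\Phi_{F_1}$ has degree $\chi(F_1)+3\le2$, whereas $t^{-1}$ has degree $4$.) This finishes the proof if $F_2$ is empty, and Lemma~\ref{lem-split} finishes it if not.
\end{proof}

\section{Proof of Theorem~\ref{th-odd}}\label{sec-pf2}

Fix a prime $p$, and let $R=\Z_{(p)}$. Choose an elliptic curve $E$ over $R$, with zero section $o$, such that $E(\C)$ has no complex multiplication. A curve of conductor $11$ or $37$ will do. For a free abelian group $\Gamma$ of finite rank, write $E_\Gamma=E\otimes\Gamma$. An element $\alpha\in\Gamma^*$ defines a morphism $\alpha:E_\Gamma\to E$. A generator of $H^1(E,\OO)$ gives a natural isomorphism $H^*(E_\Gamma,\OO)\cong\bigwedge(\Gamma^*\otimes R)$.

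The line bundle $\OO(o)$ is symmetric. By the theorem of the cube, $\alpha\mapsto\alpha^*\OO(o)$ is thus a quadratic function from $\Gamma^*$ to the Picard group of $E_\Gamma$. Hence every integral symmetric bilinear form $q$ on $\Gamma$ has an associated line bundle $L_q$. Up to isomorphism it is additive in $q$ and natural in $\Gamma$, and $L_{\alpha\otimes\alpha}=\alpha^*\OO(o)$.

\begin{lem}\label{lem-line}
\begin{itemize}
\item[(i)] If $q$ is unimodular, then $H^*(E_\Gamma,L_q)$ is free of rank one over $R$. It lies in degree $b^-(q)$, the negative index of $q$.
\item[(ii)] Suppose that $\Gamma$ has a basis $x,y$ with $q(x,x)=0$ and $q(x,y)=1$. Then restriction $H^1(E_\Gamma,L_q)\to H^1(E_{\Z x},\OO)$ is an isomorphism.
\end{itemize}
\end{lem}

\begin{proof}
(i) This is clear for $\langle1\rangle$ and $\langle-1\rangle$. The form $q\oplus\langle1\rangle\oplus\langle-1\rangle$ is odd and indefinite, hence diagonalizable. Apply the K\"unneth formula.

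(ii) In the dual basis $\alpha,\alpha'$ we have $q=(\alpha+\alpha')^2-\alpha^2+c\,\alpha'^2$ for an integer $c$. Tensor the sequence $0\to\alpha^*\OO(-o)\to\OO\to\OO_{\{\alpha=o\}}\to0$ with $(\alpha+\alpha')^*\OO(o)$, and push forward along $\alpha'$. This shows that $\mathbf R\alpha'_*L_q$ is the complex $[\OO\to\OO(o)]\otimes\OO(c\,o)$, in degrees $0$ and $1$, given by the canonical section. So the only direct image is $R^1\alpha'_*L_q\cong\OO_o$. The claim follows by base change to $o$.
\end{proof}

We now realize the cube of Section~\ref{sec-odd} on $A=E_\Lambda$. Let $P=\OO_o$, and let $u$ be a local equation of $o$. In the derived category of $E$ we have the restriction $\rho:\OO\to P$. We also have the connecting morphism $\tau:P\to\OO[1]$ of the sequence $0\to\OO\to\OO(o)\to P\to0$. The composite $\tau\rho$ generates $H^1(E,\OO)$, and we use it as the generator above. The composite $\eta=\rho\tau$ generates $\mathrm{Ext}^1(P,P)$. On the local resolution $[\OO\xrightarrow{u}\OO]$ of $P$, it acts, up to sign, as the identity from degree $-1$ to degree $0$.

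With derived pull-backs and tensor products, put
\[
\OO_S=\bigotimes_{e\in S}\alpha_e^*P\qquad(S\subset X\sqcup Y).
\]
Let $\rho_e,\tau_e,\eta_e$ be the induced operators on $\bigoplus_SH^*(A,\OO_S)$, with $\eta_e=0$ when $e\notin S$. Operators that belong to different edges commute in the graded sense.

Given integers $z_e$, deform $\OO_S$ over $R[u]/(u^2)$ by moving the support of the $e$th copy of $P$ to the point with coordinate $z_eu$. The class of the deformation of $P$ is $\pm z_e\eta$, and these classes add under tensor products. So the connecting homomorphism of the deformation on $H^*(A,\OO_S)$ is
\begin{equation}\label{eq-bock}
\pm\sum_{e\in S}z_e\eta_e,
\end{equation}
with a universal sign.

\begin{lem}\label{lem-real}
There are graded isomorphisms $M_S\otimes R\cong H^*(A,\OO_S)$ under which $s_e,s_e^*,\beta_e$ become $\rho_e,\tau_e,\eta_e$, and $\Lambda^*$ acts by cup product.
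\end{lem}

\begin{proof}
If $z_e=v_e$ for some $v\in\Lambda$, the deformation above is a translate of the constant one, so \eqref{eq-bock} is zero. Hence the $\eta_e$ satisfy \eqref{eq-cut}. They anticommute and have square zero, so $W$ acts on $H^*(A,\OO_S)$.

Choose a maximal forest $S_0\subset S$. The divisors $\{\alpha_e=o\}$, for $e\in S_0$, meet transversely in an abelian subscheme $A_S$, and $H^*(A_S,\OO)=\bigwedge\widetilde H_0(S)\otimes R$. Each $\alpha_e$ with $e\in S\setminus S_0$ vanishes on $A_S$. Such an edge contributes a factor $R[1]\oplus R$, on which $\eta_e$ maps the first summand isomorphically to the second. The $\beta_e$ for these edges form a basis of $H^1(S)$. So $H^*(A,\OO_S)$ is free of rank one over $\bigwedge W_S\otimes R$, with a generator in degree $-b_1(S)$. Normalize its isomorphism with $M_S\otimes R$ by sending $1$ to the image of $1\in H^0(A,\OO)$.

The map $\rho_e$ is $W$-linear, since $\eta\rho\in H^1(E,P)=0$. The $W$-linear maps $M_S\otimes R\to M_{S\cup e}\otimes R$ of degree zero are the multiples of $s_e$. Indeed, the generator must go to a multiple of the generator if $e$ joins two components, and otherwise to an element of $W_{S\cup e}\otimes R$ killed by $\beta_e$, times the generator. Both $\rho_e$ and $s_e$ send $1$ to $1$, so they agree. Finally, $\tau_e$ satisfies \eqref{eq-ss}, so it equals $s_e^*$.
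\end{proof}

Fix $\gamma_1,\dots,\gamma_j\in\Lambda^*$ and $v\in\Lambda'^\perp$. Let $T=R[u]/(u^m)$ with $m>|k|$, and let $\uu\in E(T)$ be the tautological point. Put $A'=E_{\Lambda'}$ and
\[
f:A'\times\Spec T\to A,\qquad f(x)=x+\uu\otimes v .
\]
Since $v$ is orthogonal to $\Lambda'$, the bundle $f^*L_Q$ is isomorphic to the pull-back of $L_{Q'}$. By Lemmas~\ref{lem-top} and~\ref{lem-line}(i), its cohomology is a shift of $\bigwedge N'^*\otimes T$. Likewise $H^*(A,L_Q)$ is a shift of $\bigwedge N^*\otimes R$.

Let $\tilde a$ generate the lowest degree part of $H^*(A,L_Q)$. Let $\omega$ generate the highest degree part of the cohomology of $f^*L_Q$ over $T$. Define $\phi\in T$, up to a unit, by letting $\phi\,\omega$ be the highest degree component of $f^*(\gamma_1\cdots\gamma_j\tilde a)$. The next two lemmas compute $\phi$ in two ways.

\begin{lem}\label{lem-filt}
If $k\ge0$, then $\phi$ is divisible by $u^k$, and its coefficient of $u^k$ is $\KJo_F(\gamma_1,\dots,\gamma_j;v)$ times a unit of $R$.
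\end{lem}

\begin{proof}
Represent $\rho$ and $\tau$ by the evident chain maps
\[
\OO\to[\OO(-o)\to\OO],\qquad [\OO\to\OO(o)]\to\OO[1],
\]
where the brackets lie in degrees $-1$ and $0$. Let $K^{-1}$ and $K^{+1}$ be their cones, shifted by $[-1]$. Then $K^\varepsilon$ is a complex of vector bundles quasi-isomorphic to $\OO(\varepsilon\,o)$. It has a two-step decreasing filtration. One graded piece is $\OO$, to which we give weight $\varepsilon$. The other is $P[-1]$ or $P$, with weight $0$.

The filtered complex $K=\bigotimes_{e\in X}\alpha_e^*K^{\varepsilon_e}$ is quasi-isomorphic to $L_Q$. Filter its \v Cech complex for a finite affine cover of $A$. By Lemma~\ref{lem-real}, the first page of the spectral sequence is $(\mathsf C\otimes R,d)$. The second page lies in the single weight $\sign Q$, by Lemma~\ref{lem-ORS}. Hence $H^*(A,L_Q)\cong H(\mathsf C)\otimes R$, compatibly with the action of $\Lambda^*$. All of this group lies in filtration level $\sign Q$, and we may take $\tilde a$ to correspond to $a$.

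Filter the \v Cech complex of $f^*K$ in the same way, giving $u$ weight one. The filtration is finite, and $f^*$ preserves it. The map $f$ identifies $A'\times\Spec T$ with the transverse intersection of the divisors $\{\alpha_y=v_y\uu\}$, $y\in Y$, in $A\times\Spec T$. So the first page is $\mathsf C'\otimes T$, and $f^*$ induces $s$ on first pages. By \eqref{eq-bock}, the first differential is $d+uw(v)$, after replacing $u$ by $-u$ if necessary.

By \eqref{eq-twist}, the map $e^{u\mu(v)}$ identifies the second page with $H(\mathsf C')\otimes T$, preserving weights. This is a free $R$-module of rank $2^{\rk N'}m$, and the abutment has the same rank. A non-zero differential would lower the rank, so the spectral sequence degenerates.

In the highest degree, the associated graded module is therefore free over $T$ on one generator of weight $\sign Q'$. We may take $\omega$ to lift this generator. Then the filtration level $\sign Q'+i$ is $u^iT\omega$. The class $f^*(\gamma_1\cdots\gamma_j\tilde a)$ lies in level $\sign Q=\sign Q'+k$, so $u^k$ divides $\phi$. Its leading term is
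\[
b\bigl(e^{u\mu(v)}s(\gamma_1\cdots\gamma_ja)\bigr)=u^k\KJo_F(\gamma_1,\dots,\gamma_j;v).\qedhere
\]
\end{proof}

Write $L_F$ for the line bundle of the intersection form on $E_{\Gamma_F}$. If $\Gamma_F$ is positive definite, let $\vartheta$ generate $H^0(E_{\Gamma_F},L_F)$. A trivialization of $L_F$ near the origin lets us regard $\vartheta(\uu\otimes v)$ as an element of $T$. Here $v$ also denotes its class in $\Gamma_F$.

\begin{lem}\label{lem-theta}
We have $k=\sign\Gamma_F$. If $\Gamma_F$ is positive definite and $j=b_1(\Sigma)$, then, up to a unit of $T$,
\[
\phi=|\Tors H_1(\Sigma)|\,\det(\gamma_1,\dots,\gamma_j)\,\vartheta(\uu\otimes v).
\]
Otherwise $\phi=0$.
\end{lem}

\begin{proof}
Let $J=N\cap\Lambda'$. Choose splittings $N'=J\oplus I_0$ and $\Lambda'=J\oplus I_0\oplus U$, so that $U$ is unimodular. The group $I_0\oplus U$ embeds in the unimodular lattice $\bar\Lambda=\Lambda/N$. Let $I$ be the saturation of $I_0$ there, and let $r$ be its rank. By Lemma~\ref{lem-top},
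\[
H_1(\Sigma)=\coker(\bar\Lambda^*\to\Lambda'^*)=J^*\oplus\coker(I^*\to I_0^*).
\]
Thus $H_1(\Sigma)/\Tors=J^*$ and $|\Tors H_1(\Sigma)|=[I:I_0]$.

The sublattice $I$ is primitive and isotropic in the unimodular lattice $U^\perp$. Given a basis $x_1,\dots,x_r$ of $I$, choose $y_1\in U^\perp$ that pairs to $1$ with $x_1$ and to $0$ with the other $x_i$. Split off $\Gamma_1=\langle x_1,y_1\rangle$, and repeat. This gives an orthogonal decomposition
\[
\bar\Lambda=U\oplus\Gamma_1\oplus\dots\oplus\Gamma_r\oplus\Gamma,
\]
in which each $\Gamma_i$ is as in Lemma~\ref{lem-line}(ii). The image of $\Lambda'^\perp$ is $I\oplus\Gamma$, so $\Gamma\cong\Gamma_F$ by Lemma~\ref{lem-top}. Since $\sign Q'=\sign U$ and each $\Gamma_i$ has signature zero, we get $k=\sign\Gamma_F$.

The class $\tilde a$ is pulled back from a generator of the cohomology on $E_{\bar\Lambda}$. The composite of $f$ with the projection to $E_{\bar\Lambda}$ factors through $E_U\times E_I\times E_\Gamma$. By Lemma~\ref{lem-line} and the K\"unneth formula, the generator restricts there to a product $a_U\otimes a_I\otimes a_\Gamma$ of generators, where $a_I\in H^r(E_I,\OO)$.

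We pull back each factor to $E_J\times E_{I_0}\times E_U\times\Spec T$. The class $a_U$ is unchanged. The map to $E_I$ is the isogeny $E_{I_0}\to E_I$ followed by a translation by a $T$-point. Since $\Spec T$ is affine, this translation does not affect the pull-back of $H^*(E_I,\OO)$. So $a_I$ becomes $[I:I_0]$ times a generator of $H^r(E_{I_0},\OO)$. The class $a_\Gamma$ is pulled back along $\uu\otimes v:\Spec T\to E_\Gamma$. The result is zero if $b^-(\Gamma)>0$, and is $\vartheta(\uu\otimes v)$ otherwise.

Finally multiply by $\gamma_1\cdots\gamma_j$. The components of the $\gamma_i$ in $I_0^*$ and $U^*$ act as zero, for reasons of degree. The components in $J^*$ reach the highest degree only if $j=\rk J$, and they then contribute their determinant.
\end{proof}

The last ingredient is a theorem of Smith and Varley \cite{SV}; see also \cite{EL}. \emph{If the theta divisor of a complex principally polarized abelian variety of dimension $n$ has a point of multiplicity at least $n$, then the polarized variety is a product of $n$ elliptic curves.}

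\begin{proof}[Proof of Theorem~\ref{th-odd}]
If $k<0$, then $\KJo_F=0$ and $\Gamma_F$ is not positive definite. If $k\ge0$, part (i) follows from Lemmas~\ref{lem-filt} and~\ref{lem-theta}.

Suppose that $\Gamma_F$ is positive definite of rank $n$, so that $k=n$. Take the $\gamma_i$ to be a basis of $H_1(\Sigma)/\Tors$. Since $T$ is torsion-free, the two lemmas show that
\[
\vartheta(\uu\otimes v)\in u^nT\qquad\text{for all }v\in\Gamma_F .
\]
Pass to $\C$, and expand $\vartheta$ at the origin in linear coordinates on $\Gamma_F\otimes\C$. Its first non-zero homogeneous term is non-zero at some lattice point, so that term has degree at least $n$.

The bundle $L_F$ is a principal polarization, because $\Gamma_F$ is positive definite and unimodular. Its theta divisor $\{\vartheta=0\}$ has multiplicity at least $n$ at the origin. Hence $(E_{\Gamma_F},L_F)$ is, over $\C$, a polarized product of $n$ elliptic curves. As $E$ has no complex multiplication, the projections to the factors come from endomorphisms of $\Gamma_F$. They split $\Gamma_F$ into an orthogonal sum of lattices of rank one. By unimodularity we obtain an orthonormal basis $\ee_1,\dots,\ee_n$.

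Now return to $R$. In this basis $L_F$ is the exterior product of $n$ copies of $\OO(o)$, and $\vartheta$ is a unit times the product of the canonical sections. Thus, up to a unit,
\[
\vartheta(\uu\otimes v)\equiv u^n\prod_{i=1}^n(\ee_i\cdot v)\pmod{u^{n+1}} .
\]
By Lemmas~\ref{lem-filt} and~\ref{lem-theta}, the two sides of the formula in (ii) agree up to a unit of $\Z_{(p)}$ at each integral point $(\gamma_1,\dots,\gamma_j,v)$. This holds for every prime $p$, so their squares agree. Both sides are polynomials, so they agree up to one overall sign.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor-link} and~\ref{cor-don}]
For orientable $F$ we have $\sign\Gamma_F=k=0$, so $\Gamma_F$ is positive definite only if it is zero. Theorem~\ref{th-odd} with $j=0$ then gives Corollary~\ref{cor-link}. Corollary~\ref{cor-don} is Theorem~\ref{th-odd}(ii), applied to $F$ or to its mirror image.
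\end{proof}

\end{document}
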